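\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{[-1,1]^N}
\newcommand{\FT}{F_{\mathrm{TAP}}}
\newcommand{\feq}{f_{\mathrm{eq}}}
\newcommand{\Obs}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Var}{\operatorname{Var}}

\title{TAP states at all deviations of the free energy:\\
optimal speed and the full rate function in Ising spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

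\begin{document}
\maketitle

\begin{abstract}
We compare the free energy $\log Z_N$ of a mixed $p$-spin Ising spin glass with the maximum $M_N$ of the generalized TAP free energy. Pei showed that they differ by more than $tN$ with superexponentially small probability. We prove that this probability is $e^{-\Theta(N^2)}$. In particular, lower deviations of the free energy and of the ground state energy have speed at least $N^2$. We then prove a full large deviation principle for $N^{-1}\log Z_N$ and $N^{-1}M_N$. Above the range of the fractional moments the rate function is an explicit min--max over two real parameters, and it need not be convex. At every upper level we also locate the magnetization laws of the states that carry the deviation. No result requires convexity of the mixture.
\end{abstract}

\section{Introduction}

Consider the mixed $p$-spin Hamiltonian
\begin{equation}\label{eq:H}
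 H_N(x)=\sum_{p\ge2}\beta_pN^{-(p-1)/2}\langle g^{(p)},x^{\otimes p}\rangle,\qquad x\in\cube,
\end{equation}
where the $\beta_p\ge0$ are not all zero and the entries of $g=(g^{(p)})_{p\ge2}$ are independent standard Gaussian variables. Its covariance is $N\xi(R(x,y))$, with $\xi(t)=\sum_p\beta_p^2t^p$ and $R(x,y)=x\cdot y/N$. Our standing assumption is that \emph{the radius of convergence of $\xi$ exceeds one}. Put $\Sigma_N=\{-1,1\}^N$ and $Z_N=2^{-N}\sum_{\sigma\in\Sigma_N}e^{H_N(\sigma)}$. Let $M_N$ be the maximum over $\cube$ of the generalized TAP free energy $\FT$ of Chen, Panchenko and Subag \cite{CPS}, recalled in \eqref{eq:FT}.

Pei \cite[Theorem~1]{Pei} proved that $\Prob(|M_N-\log Z_N|>tN)$ decays faster than $e^{-cN}$ for every $c$. Our first result gives the true speed.

\begin{theorem}[The optimal speed]\label{thm:speed}
For every $t>0$ there are $c,C>0$ such that the following hold for all large $N$.
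\begin{enumerate}
\item[(a)] $e^{-CN^2}\le\Prob\bigl(|M_N-\log Z_N|>tN\bigr)\le e^{-cN^2}$.
\item[(b)] With probability at least $1-e^{-cN^2}$, every $b\in\R^N$ of Euclidean norm $|b|\le cN$ satisfies
\[
 \Bigl|\max_{m\in\cube}\{\FT(m)+b\cdot m\}-\log\Bigl(2^{-N}\sum_{\sigma\in\Sigma_N}e^{H_N(\sigma)+b\cdot\sigma}\Bigr)\Bigr|\le tN .
\]
\end{enumerate}
\end{theorem}

An external field of bounded strength has $|b|=O(\sqrt N)$, so (b) covers all such fields at once, including those chosen after seeing the disorder. Let $\feq$ be the Parisi value, and let $e_*$ be the limit of $N^{-1}\max_{\Sigma_N}H_N$. Since $\FT(0)=N\feq$, the theorem contains a bound on lower tails.

\begin{corollary}[Lower deviations]\label{cor:lower}
For every $t>0$ there is $c>0$ such that, for all large $N$,
\[
 \Prob\bigl(\log Z_N<N(\feq-t)\bigr)\le e^{-cN^2},\qquad
 \Prob\Bigl(\max_{\Sigma_N}H_N<N(e_*-t)\Bigr)\le e^{-cN^2}.
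\]
If $\beta_2>0$, both probabilities are at least $e^{-CN^2}$ for some $C$.
\end{corollary}

This speed was predicted for the Sherrington--Kirkpatrick (SK) model by Parisi and Rizzo \cite{PR} and proved for spherical ground states by Huang and Sellke \cite{HS}. For Ising spins it is recorded as expected in \cite[Section~1]{CGKLM}.

\subsection{Setting and the rate function}

We use the normalization of \cite{Bou,Pei}. Write $q_x=R(x,x)$, $\mu_x=N^{-1}\sum_i\delta_{x_i}$ and $\vartheta(q)=q\xi'(q)-\xi(q)$. A \emph{coefficient} is a bounded measurable function $\gamma:[0,1)\to[0,\infty)$. A probability measure $\zeta$ on $[0,1]$ is identified with the coefficient $\zeta(t)=\zeta([0,t])$. Let $\Phi_\gamma$ solve
\[
 \partial_t\Phi_\gamma+\tfrac12\xi''(t)\bigl(\partial_x^2\Phi_\gamma+\gamma(t)(\partial_x\Phi_\gamma)^2\bigr)=0,\qquad\Phi_\gamma(1,x)=\log\cosh x,
\]
and put
\[
 P(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\xi''\gamma\,dt,\qquad
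 \Phi^*_\gamma(q,a)=\inf_x\{\Phi_\gamma(q,x)-ax\},\qquad \feq=\min_\zeta P(\zeta).
\]
For a law $\mu$ on $[-1,1]$ with second moment $q$, let
$T(\mu,\zeta)=\int\Phi_\zeta^*(q,a)\,\mu(da)-\frac12\int_q^1t\xi''\zeta\,dt$ and $T(\mu)=\inf_\zeta T(\mu,\zeta)$. The TAP functions are
\begin{equation}\label{eq:FT}
 F_\zeta(m)=H_N(m)+NT(\mu_m,\zeta),\qquad \FT(m)=H_N(m)+NT(\mu_m).
\end{equation}

The rate function is built from two objects. The first is
\[
 \Lambda(\theta)=\theta\min\{P(\zeta):\zeta(\{0\})\ge\theta\},\quad 0\le\theta\le1,\qquad\text{with}\quad f_1=\Lambda'_-(1)\in[\feq,\infty).
\]
The second is explicit. For $q\in[0,1]$ and $\theta>0$ let $\gamma_{q,\theta}=\theta\ind_{[0,q)}+\ind_{[q,1)}$ and, with $z$ standard Gaussian,
\begin{equation}\label{eq:Lq}
 \Lambda_q(\theta)=\theta P(\gamma_{q,\theta})
 =\log\E\cosh^\theta\bigl(z\sqrt{\xi'(q)}\bigr)+\frac\theta2\bigl(\xi(1)-\xi'(q)\bigr)-\frac{\theta(\theta-1)}2\vartheta(q).
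\end{equation}
Define
\begin{equation}\label{eq:I}
 I(f)=\begin{cases}
 +\infty,& f<\feq,\\[2pt]
 \displaystyle\max_{0\le\theta\le1}\{\theta f-\Lambda(\theta)\},&\feq\le f\le f_1,\\[6pt]
 \displaystyle\min_{0\le q\le1}\ \sup_{\theta\ge1}\{\theta f-\Lambda_q(\theta)\},& f>f_1.
 \end{cases}
\end{equation}
As in \cite{Bou,Pei}, $\mathcal E_{N,\eps}(f)$ is the event that for some $\zeta$ the function $F_\zeta$ has a critical point $x\in(-1,1)^N$ at which both $N^{-1}F_\zeta$ and $N^{-1}\FT$ are within $\eps$ of $f$.

\begin{theorem}[The full large deviation principle]\label{thm:ldp}
\leavevmode
\begin{enumerate}
\item[(a)] Both $N^{-1}\log Z_N$ and $N^{-1}M_N$ satisfy the large deviation principle on $\R$ at speed $N$ with the good rate function $I$. This function is finite and strictly increasing on $[\feq,\infty)$.
\item[(b)] If $\sum_p2^p\beta_p^2<\infty$, then for every $f>\feq$, for inner and for outer probability,
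\[
 \lim_{\eps\downarrow0}\liminf_{N\to\infty}\frac1N\log\Prob(\mathcal E_{N,\eps}(f))
 =\lim_{\eps\downarrow0}\limsup_{N\to\infty}\frac1N\log\Prob(\mathcal E_{N,\eps}(f))=-I(f).
\]
\item[(c)] If $\xi''(1)\le\frac15$, then $I(f)\ge\frac1{16}$ for every $f>\feq$, while $I(\feq)=0$. In particular $I$ is then not convex.
\end{enumerate}
\end{theorem}

Theorem~2 of \cite{Pei} gives the rate in (a) and (b) on the bounded interval $(\feq,f_1)$, unconditionally when $\xi$ is convex on $[-1,1]$ and $\sum_p2^p\beta_p^2<\infty$. That interval is empty in the replica-symmetric phase, and above it \cite{Pei} has only the first-moment bound. By (c), the remaining part of the rate function cannot be obtained as a Legendre transform of the moments of $Z_N$, even for the SK model.

\subsection{The states at an upper level}

The Auffinger--Chen process of $\gamma$ solves $dX_t=\xi''\gamma\,\partial_x\Phi_\gamma(t,X_t)\,dt+\sqrt{\xi''}\,dB_t$ with $X_0=0$, and $\alpha_t=\partial_x\Phi_\gamma(t,X_t)$ is a martingale. The \emph{obstacle} and the \emph{field law} of $\gamma$ are
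\[
 \Obs_\gamma(r)=\frac12\int_r^1\xi''(t)(\E\alpha_t^2-t)\,dt,\qquad L^\gamma_q=\Law(\alpha_q).
\]
For $f\in(\feq,f_1]$ let $\theta_f\in(0,1]$ attain the maximum in \eqref{eq:I}, let $\zeta_f$ attain the minimum in $\Lambda(\theta_f)$, and let $\mathcal L_f$ consist of the laws $L_q^{\zeta_f}$ for which $q$ minimizes $\Obs_{\zeta_f}$ over $(0,1]$. For $f>f_1$ let $\mathcal L_f$ consist of the laws $L_q^{\gamma_{q,\theta}}$ for which $q$ attains the minimum in \eqref{eq:I} and $\theta$ attains the supremum at $q$. We write $W_1$ for the Wasserstein distance.

\begin{theorem}[Localization and field law at every level]\label{thm:loc}
For all $f>\feq$ and $\kappa>0$ there are $\delta,c>0$ such that, for all large $N$,
\[
 \Prob\bigl(\exists m\in\cube:\ \FT(m)\ge N(f-\delta),\ W_1(\mu_m,\mathcal L_f)\ge\kappa\bigr)\le e^{-N(I(f)+c)}.
\]
\end{theorem}

Since $q_m$ is the second moment of $\mu_m$, this also localizes the self-overlap. For convex $\xi$ and $f<f_1$ the statement is \cite[Theorem~3(i)--(ii)]{Pei}.

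\subsection{How the proofs work}

\paragraph{Theorem~\ref{thm:speed}: isoperimetry and rounding.}
By Gaussian isoperimetry, it is enough that for a typical disorder the TAP approximation survives every shift of $g$ of norm $\delta N$. Such a shift can change $H_N$ by order $N^{3/2}$, but the change is nearly constant on each of $e^{\eps N}$ convex sets covering the cube. We show that $\log Z_N$ can be compared with $\FT$ on such sets. The hard direction needs the band around a point $m$ to keep its free energy under exponentially many orthogonality constraints. If it did not, a cheap shift of the disorder would raise the band free energy, and its upper tail would be at least Gaussian. A fractional-moment bound excludes this.

\paragraph{Theorems~\ref{thm:ldp} and~\ref{thm:loc}: one radius at a time.}
The TAP maximum on the sphere $\{q_m=q\}$ has exponential moments bounded by $\Lambda_q$, which gives the upper bound. At the optimal radius, the min--max in \eqref{eq:I} forces the obstacle of $\gamma_{q,\theta}$ to be minimal at $q$. A cavity bound then shows that the moment on this sphere is exactly $\Lambda_q(\theta)$. We can therefore tilt the maximum on one sphere at levels that no tilt of $Z_N$ reaches.

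\subsection{Earlier work and organization}

Proposition~\ref{prop:hull} is Pei's Ramsey argument \cite[Section~2.2]{Pei}, applied to conditioned Gibbs measures. The idea that exponentially many orthogonal near-optimal states yield the speed $N^2$ is due to Huang and Sellke \cite{HS}. For Ising ground states with even $\xi$, such families were constructed by Chen, Handschy and Lerman \cite{CHL}. We need them in every band and for every $\xi$, and our argument is a large-deviation version of the passage from superconcentration to multiple peaks \cite{Cha,DEZ}. We treat the shift as a function of low gradient complexity, in the spirit of \cite{CD,BM,Eld}.

The formula $N^{-1}\log\E Z_N^\theta\to\Lambda(\theta)$ for $0<\theta<1$ is not ours. It is due to Talagrand \cite{Tal07} for even $\xi$, who also studied moments of order above one. It is stated for entire $\xi$ in \cite[Theorem~2.1]{CGKLM}, with the non-convex upper bound sketched. We need its two halves for bands and for soft spins, so Appendix~\ref{app:tilt} proves them by the methods of \cite{Gue,ASS,Pan,CGKLM}. Proposition~\ref{prop:shell} is an asymptotic form, without convexity, of the comparisons of Boursier \cite{Bou} and Pei \cite[Proposition~3.2]{Pei}, and the variations in Section~\ref{sec:loc} are Pei's. The martingale form of the Parisi functional comes from \cite{AC15b,Mou}. For the behavior of $I$ near $\feq$, see \cite{PeiB}.

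Sections~\ref{sec:speed} and~\ref{sec:many} prove Theorem~\ref{thm:speed} and Corollary~\ref{cor:lower}. Sections~\ref{sec:ldp} and~\ref{sec:loc} prove Theorems~\ref{thm:ldp} and~\ref{thm:loc}. Appendix~\ref{app:facts} states the known facts (A1)--(A7) that we use. The constant $C$ may change from line to line, and ``w.h.p.'' means with probability tending to one.

\section{The optimal speed: Theorem~\ref{thm:speed} and Corollary~\ref{cor:lower}}\label{sec:speed}

\subsection{Two typical estimates and the proof of Theorem~\ref{thm:speed}}

For $U\subset\Sigma_N$ put $Z_N(U)=2^{-N}\sum_{\sigma\in U}e^{H_N(\sigma)}$. A \emph{direction} is a vector $v\in\R^N$ with $q_v\le1$. For a set $S$ of directions let
\[
 \B(m,S,\eps)=\{\sigma\in\Sigma_N:\ |R(\sigma-m,v)|\le\eps\ \text{for all }v\in S\}.
\]
The theorem follows from two statements about a typical disorder and one deterministic lemma.

\begin{proposition}[Convex hulls]\label{prop:hull}
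Let $\eps>0$. W.h.p., every nonempty $U\subset\Sigma_N$ satisfies
$\log Z_N(U)\le\max_{\operatorname{conv}U}\FT+\eps N$.
\end{proposition}

\begin{proposition}[Exponentially many constraints]\label{prop:many}
For every $\eps>0$ there is $c>0$ such that, for all large $N$ and each $m\in\cube$, the following event has probability at least $3/4$: every set $S$ of at most $e^{cN}$ directions satisfies
\begin{equation}\label{eq:many}
 \log Z_N(\B(m,S,\eps))\ge\FT(m)-\eps N .
\end{equation}
\end{proposition}

\begin{lemma}[Covering and rounding]\label{lem:round}
For all $c,\eps\in(0,1)$ there is $\delta>0$ such that, for all large $N$ and every positive semidefinite $N\times N$ matrix $A$ with Hilbert--Schmidt norm $\|A\|_{\rm HS}\le\delta N$, the following hold.
\begin{enumerate}
\item[(a)] At most $e^{\eps N}$ sets $K_j=\{x\in\cube:|A(x-x_j)|\le\eps N\}$, with $x_j\in\cube$, cover $\cube$.
\item[(b)] There is a set $S$ of at most $e^{cN}$ directions such that, for all $m\in\cube$ and $\sigma\in\B(m,S,\eps)$, some $\tau\in\Sigma_N$ with $|A(\tau-m)|\le\eps N$ differs from $\sigma$ in at most $3\eps N$ coordinates.
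\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:speed}, given these three statements]
A superscript $g$ or $h$ indicates the array of coefficients used in \eqref{eq:H}.

\emph{Isoperimetry.} Fix a small $\eps>0$. Take $c$ from Proposition~\ref{prop:many} and then $\delta$ from Lemma~\ref{lem:round}. For $m$ in the grid $(N^{-1}\mathbb Z\cap[-1,1])^N$, let $G_m$ be the set of $g$ for which $|\nabla H_N^g|\le C\sqrt N$ on the cube and the events of Propositions~\ref{prop:hull} and~\ref{prop:many} hold, the latter at $m$. By (A1), $\Prob(G_m)\ge1/2$. The Gaussian isoperimetric inequality \cite{Bor} shows that, outside an event of probability at most $(2N+1)^Ne^{-\delta^2N^2/8}$, the disorder can be written for every grid point $m$ as
\[
 g+h,\qquad g\in G_m,\qquad |h|\le\delta N/2 .
\]
Fix such $m,g,h$ and a field $b$ with $|b|\le\delta N/2$. Put $\phi(x)=H_N^h(x)+b\cdot x$. We must compare
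\[
 M'=\max_{\cube}(\FT^g+\phi)\qquad\text{and}\qquad\log Z',\quad Z'=2^{-N}\sum_\sigma e^{H_N^g(\sigma)+\phi(\sigma)}.
\]

\emph{The shift.} For $u\in\R^N$ let $a_pu$ be the contraction of the symmetrization of $h^{(p)}$ with $u$ in one index. For $x\in\cube$,
\[
 \nabla\phi(x)\cdot u=b\cdot u+\sum_pp\beta_p\bigl\langle a_pu,(x/\sqrt N)^{\otimes(p-1)}\bigr\rangle .
\]
Let $A=(bb^{\mathsf T}+\sum_pa_p^{\mathsf T}a_p)^{1/2}$. Then $\|A\|_{\rm HS}^2\le|b|^2+|h|^2\le\delta^2N^2$. Since $\sum_pp^2\beta_p^2<\infty$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:phi}
 |\phi(x)-\phi(y)|\le C|A(x-y)|,\qquad x,y\in\cube,
\end{equation}
with $C$ depending only on $\xi$.

\emph{Upper bound on $Z'$.} The sets $K_j$ of Lemma~\ref{lem:round}(a) are convex, and $\phi$ oscillates by at most $2C\eps N$ on each. Applying Proposition~\ref{prop:hull} to every nonempty $K_j\cap\Sigma_N$ and summing over $j$ gives $\log Z'\le M'+C\eps N$.

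\emph{Lower bound on $Z'$.} Take $S$ and the map $\sigma\mapsto\tau$ from Lemma~\ref{lem:round}(b). The gradient bound gives $|H_N^g(\tau)-H_N^g(\sigma)|\le C\sqrt\eps N$. Each $\tau$ has at most $\sum_{j\le3\eps N}\binom Nj\le e^{C\sqrt\eps N}$ preimages, and $\phi(\tau)\ge\phi(m)-C\eps N$ by \eqref{eq:phi}. Hence, by \eqref{eq:many},
\[
 \log Z'\ge\phi(m)+\log Z_N^g(\B(m,S,\eps))-C\sqrt\eps N\ge\FT^g(m)+\phi(m)-C\sqrt\eps N .
\]
The function $\FT^g+\phi$ does not depend on the decomposition, so this bound holds at all grid points. Every point of the cube is within distance $N^{-1/2}$ of the grid, $H_N^g+\phi$ is $CN$-Lipschitz, and $T$ is uniformly continuous by (A3). Thus $\log Z'\ge M'-C\sqrt\eps N-o(N)$. Taking $\eps$ small proves (b) and the upper bound in (a).

\emph{Optimality.} Choose $p$ with $\beta_p>0$, put $n=\lfloor N/2\rfloor$, and let
\[
 \phi(x)=\lambda\Bigl(\frac1N\sum_ix_i\Bigr)^{p-2}\Bigl(\sum_{i\le n}x_i^2-\sum_{n<i\le2n}x_i^2\Bigr).
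\]
Then $\phi=H_N^h$, where $h^{(p)}$ has at most $N^{p-1}$ nonzero entries, each of modulus $\lambda\beta_p^{-1}N^{(3-p)/2}$. So $|h|\le\lambda N/\beta_p$. The function $\phi$ vanishes on $\Sigma_N$, and it is at least $3^{1-p}\lambda N$ at the indicator vector $x$ of $\{1,\dots,n\}$. W.h.p.\ $\FT(x)-\log Z_N\ge-CN$. For a large constant $\lambda$, the disorder $g+h$ therefore has $M_N-\log Z_N>tN$ w.h.p., and (A2) gives the lower bound in (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
The first bound follows from Theorem~\ref{thm:speed} and $M_N\ge\FT(0)=N\feq$. For the second, apply the first to $\beta H_N$. Its normalized partition function is at most $\exp(\beta\max_{\Sigma_N}H_N)$, and its Parisi value divided by $\beta$ tends to $e_*$ as $\beta\to\infty$. If $\beta_2>0$, a shift of the diagonal of $g^{(2)}$ of norm $2tN/\beta_2$ lowers $H_N$ by $2tN$ on all of $\Sigma_N$, and (A2) applies.
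\end{proof}

\subsection{Covering and rounding}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
(a) For a standard Gaussian vector $z$ we have $\E\sup_{x\in\cube}z\cdot Ax\le\sqrt N\|A\|_{\rm HS}$. By Sudakov's minoration, an $\eps N$-separated subset of $A(\cube)$ has at most $\exp(C\delta^2N/\eps^2)$ points. Take a maximal one.

(b) Let $V$ be spanned by the eigenvectors of $A$ with eigenvalue above $\eps\sqrt N/4$, so that $d=\dim V\le16\delta^2N/\eps^2$. For $v\in V$ let $\chi(v)\in\cube$ be obtained by clipping each coordinate to $[-1,1]$. Round each coordinate of $\chi(v)$ down to $-1+\eps\mathbb Z$, and let $S$ be the set of resulting vectors. Such a vector is determined by which of the at most $2N/\eps$ inequalities $v_i\ge-1+k\eps$, $1\le k\le2/\eps$, hold. These are half-spaces in a space of dimension $d$, so the Sauer--Shelah lemma gives
\[
 |S|\le\sum_{j\le d+1}\binom{\lceil2N/\eps\rceil}{j}\le e^{cN}
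\]
when $\delta$ is small.

Let $\sigma\in\B(m,S,\eps)$. Then $\chi(v)\cdot(\sigma-m)\le3\eps N$ for all $v\in V$. In each coordinate,
\[
 |\sigma_i-v_i|+v_im_i\ge1-\chi(v)_i(\sigma_i-m_i).
\]
Indeed, equality holds for $|v_i|\le1$, and the left side is nondecreasing in $v_i\ge1$ and nonincreasing in $v_i\le-1$. Linear programming duality now gives
\[
 \max\{x\cdot\sigma:\ x\in\cube,\ x-m\perp V\}=\inf_{v\in V}\{\|\sigma-v\|_1+v\cdot m\}\ge N-3\eps N .
\]
A maximizer $x$ satisfies $\|x-\sigma\|_1\le3\eps N$. It also satisfies $|A(x-m)|\le\eps N/2$, because $x-m\perp V$.

Let $\tau\in\Sigma_N$ have independent coordinates and mean $x$. It differs from $\sigma$ in at most $3\eps N/2$ coordinates on average, and $\E|A(\tau-x)|^2\le\delta^2N^2$. If $\delta\le\eps/4$, Markov's inequality gives a realization with both required properties.
\end{proof}

\subsection{Two consequences of the band theorem}

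The sets $B_n(m,\eps')$ and the band free energy $F_n$ are defined in (A4). By the truncation in (A3), we may assume in this subsection that $\xi$ is a polynomial.

\begin{proof}[Proof of Proposition~\ref{prop:hull}]
Take $\eps'$ and $n>4/\eps'$ from (A4) with accuracy $\eps/2$. Cut $[-1,1]$ into $J$ intervals of length at most $\eps'/2$. Let $G$ be the Gibbs measure conditioned on $U$. By Ramsey's theorem there is $r=r(J,n)$ such that any $r$ configurations include $2n$ whose mutual overlaps all lie in one interval. Apply this to $r$ independent samples from $G$. A union bound gives an interval that contains all mutual overlaps of $2n$ samples with probability at least $\kappa=[J\binom r{2n}]^{-1}$.

Fix values of the last $n$ samples for which the conditional probability is at least $\kappa$, and let $m\in\operatorname{conv}U$ be their average. On the event in question, each $R(\sigma^i,m)$ with $i\le n$ lies in the interval, and $q_m$ lies within $2/n$ of it. Hence $G^{\otimes n}(B_n(m,\eps'))\ge\kappa$, and so $F_n(m)\ge\log Z_N(U)+n^{-1}\log\kappa$. On the event of (A4), which does not depend on $U$, the claim follows.
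\end{proof}

\begin{lemma}[Boundedly many constraints]\label{lem:few}
Fix $k\ge1$ and $\eps>0$. W.h.p., \eqref{eq:many} holds for all $m\in\cube$ and all sets $S$ of at most $k$ directions.
\end{lemma}

\begin{proof}
If $(\sigma^j)_{j\le n}\in B_n(m,\eps')$, the vectors $\sigma^j-m$ have self-overlaps at most $4$ and mutual overlaps of modulus at most $3\eps'$. Bounding the norm of their Gram matrix gives $\sum_jR(\sigma^j-m,v)^2\le4+3\eps'n$ for every direction $v$. So at most a fraction $\omega=k(4/n+3\eps')/\eps^2$ of the $\sigma^j$ lie outside $\B=\B(m,S,\eps)$. Therefore
\[
 e^{nF_n(m)}\le2^nZ_N(\B)^{(1-\omega)n}Z_N^{\omega n}.
\]
Use (A4) with accuracy $\eps/2$, taking $\eps'$ small and then $n$ large so that $\omega$ is small. W.h.p.\ $|\log Z_N|$ and $\sup|\FT|$ are at most $CN$. Then $\log Z_N(\B)\ge\FT(m)-\eps N/2-C\omega N-2$.
\end{proof}

\section{Exponentially many constraints in a band: Proposition~\ref{prop:many}}\label{sec:many}

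\subsection{The band problem is flat at its lower end}

For $m\in(-1,1)^N$, $q=q_m$, a probability measure $\zeta$ on $[q,1]$ and $b\in\R^N$, put
\[
 V(\zeta,b)=\frac1N\sum_i\{\Phi_\zeta(q,b_i)-m_ib_i\}-\frac12\int_q^1t\xi''\zeta\,dt .
\]
Then $T(\mu_m)=\inf V$. By (A3) and compactness the infimum is attained, at a pair $(\zeta,b)$ with $|b_i|\le C/(1-|m_i|)$. The next lemma uses convexity on an initial gap, as in \cite{AC15a} and \cite[Lemma~6.2]{Pei}; a related property of band order parameters appears in \cite{CPS}.

\begin{lemma}[An atom at the bottom is cheap]\label{lem:flat}
There is $K$, depending only on $\xi$, such that this pair satisfies
$V((1-\theta)\zeta+\theta\delta_q,b)\le T(\mu_m)+K\theta^2$ for all $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
Let $X^i$ be the Auffinger--Chen process of $\zeta$ started at $(q,b_i)$. Put
\[
 \Gamma(t)=\frac1N\sum_i\E\,\partial_x\Phi_\zeta(t,X_t^i)^2,\qquad O(r)=\frac12\int_r^1\xi''(t)(\Gamma(t)-t)\,dt .
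\]
Optimality of $b$ gives $\partial_x\Phi_\zeta(q,b_i)=m_i$, so $\Gamma(q)=q$. By (A6), for $r\in[q,1]$,
\begin{equation}\label{eq:move}
 V((1-\theta)\zeta+\theta\delta_r,b)\le T(\mu_m)+\theta\Bigl(O(r)-\int O\,d\zeta\Bigr)+K\theta^2 .
\end{equation}
Letting $\theta\downarrow0$ shows that $\zeta$ is supported on the minimizers of $O$ over $[q,1]$. It remains to show that $q$ is one of them.

Let $r$ be the least point of the support of $\zeta$, and suppose that $r>q$. Since $\Gamma(1)<1$ we have $O'(1)>0$. So $r<1$, and $O'(r)=0$ gives $\Gamma(r)=r$. On $[q,r)$ the function $\Phi_\zeta$ solves a backward heat equation. There $\partial_x^2\Phi_\zeta(t,X^i_t)$ is a martingale, and It\^o's formula gives
\[
 \Gamma'(t)=\xi''(t)\,\frac1N\sum_i\E\,\partial_x^2\Phi_\zeta(t,X_t^i)^2 .
\]
This is nondecreasing, so $\Gamma$ is convex on $[q,r]$ and $\Gamma(t)\le t$ there. Hence $O(q)\le O(r)$, and \eqref{eq:move} at the point $q$ proves the lemma.
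\end{proof}

\subsection{Proof of Proposition~\ref{prop:many}}

By (A3) we may assume that $\xi$ is a polynomial, of degree $D$. We may also assume that $m\in[-1+\eta,1-\eta]^N$ for a fixed $\eta\in(0,\eps/2)$. Indeed, $\B((1-\eta)m,S,\eps/2)\subset\B(m,S,\eps)$, and by (A1) and (A3), w.h.p.\ $\FT((1-\eta)m)\ge\FT(m)-\eps N/2$ when $\eta$ is small. Finally, since $\B(m,S,\eps)$ increases with $\eps$, it suffices to prove \eqref{eq:many} with the error $C\eps N$, where $C$ depends only on $\xi$. All estimates below are uniform in $m$. Write $q=q_m$ and $T=T(\mu_m)$.

\emph{Step 1: the band field.} Put $\hat\xi(s)=\xi(q+s)-\xi(q)-\xi'(q)s$. This polynomial has nonnegative coefficients, no term of degree below two, and leading coefficient $\beta_D^2$. On $m^\perp$ the field $y\mapsto H_N(m+y)$ has covariance $N\xi(q+R(y,y'))$, so its homogeneous parts are independent. Hence $H_N(m+y)-H_N(m)-\nabla H_N(m)\cdot y$ has covariance $N\hat\xi(R(y,y'))$ there. Extend it, with extra randomness, to a mixed Hamiltonian $\hat H$ on $\R^N$ with mixture $\hat\xi$.

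Let $e$ and $e'$ be $m$ and $\nabla H_N(m)$ rescaled to self-overlap one, or zero if they vanish. Projecting $\sigma-m$ onto $m^\perp$ and using (A1), we find that w.h.p., for all $\sigma\in\Sigma_N$,
\begin{equation}\label{eq:recenter}
 |H_N(\sigma)-H_N(m)-\hat H(\sigma-m)|\le CN\bigl(|R(\sigma-m,e)|+|R(\sigma-m,e')|\bigr).
\end{equation}
Let $(\zeta,b)$ be as in Lemma~\ref{lem:flat}, so that $|b_i|\le C/\eta$. For $\eps_1\in(0,\eps)$, to be chosen later, set
\[
 \Y=\{y\in\Sigma_N-m:\ |R(y,e)|\le\eps_1,\ |R(y,b)|\le\eps_1\},\qquad \hat Z(U)=2^{-N}\sum_{y\in U}e^{\hat H(y)}.
\]
Apply Lemma~\ref{lem:few} to the directions $e$, $e'$ and $\eta b/C$ with a small enough tolerance, and use \eqref{eq:recenter}. For all fixed $c,\eps_1>0$ this gives
\begin{equation}\label{eq:typical}
 \log\hat Z(\Y)\ge N(T-c)\qquad\text{w.h.p.}
\end{equation}

\emph{Step 2: a fractional moment.} We claim that, for fixed $\theta\in(0,1)$,
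\begin{equation}\label{eq:frac}
 \frac1{N\theta}\log\E\hat Z(\Y)^\theta\le T+K\theta^2+C\eps_1+o(1).
\end{equation}
Let $\zeta'=(1-\theta)\zeta+\theta\delta_q$ and $a(t)=\int_t^1\xi''\zeta'$. Each $y\in\Y$ has $q_y=1-q-2R(y,m)$, which is within $2\eps_1$ of $1-q$. We apply Proposition~\ref{prop:guerra} to $\hat\xi$, with $\beta=1$, $w=-N\log2$, $Q=1-q$, $\bar q=4$ and $\gamma(s)=\zeta'(q+s)\ge\theta$.

With $b'=b+a(q)m$ we have $|b'\cdot y|\le C\eps_1N$ on $\Y$. So the terminal function in that proposition satisfies
\[
 \log\Bigl(2^{-N}\sum_{y\in\Y}e^{z\cdot y}\Bigr)\le C\eps_1N+\sum_i\bigl\{\log\cosh(z_i+b_i')-m_i(z_i+b_i')\bigr\}.
\]
Substitution shows that the Parisi equation for $\zeta'$ with terminal value $\log\cosh x-m_ix$ is solved by
$\Phi_{\zeta'}(t,x-m_ia(t))-m_ix+\frac12m_i^2a(t)$. At $(q,b_i')$ this equals $\Phi_{\zeta'}(q,b_i)-m_ib_i-\frac12m_i^2a(q)$. Since $\hat\xi''(s)=\xi''(q+s)$, the left side of \eqref{eq:frac} is at most
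\[
 \frac1N\sum_i\{\Phi_{\zeta'}(q,b_i)-m_ib_i\}-\frac q2a(q)-\frac12\int_q^1(t-q)\xi''\zeta'\,dt+C\eps_1+o(1).
\]
The first three terms add up to $V(\zeta',b)$, and Lemma~\ref{lem:flat} gives \eqref{eq:frac}.

\emph{Step 3: few caps cannot carry the band.} Let $\Y_S=\{y\in\Y:|R(y,v)|\le\eps\text{ for all }v\in S\}$. Call a realization of $\hat H$ \emph{bad} if some set $S$ of at most $e^{cN}+1$ directions has $\log\hat Z(\Y_S)\le N(T-\eps)$. There are finitely many possible sets $\Y_S$, so $S$ can be chosen measurably. We show that, for suitable $c\in(0,\eps/4)$ and $\eps_1$, $\hat H$ is bad with probability at most $1/10$ for all large $N$. Suppose otherwise.

Write $\hat H=\sqrt{1-s^2}\,H^0+sH^1$, with $H^0,H^1$ independent copies of $\hat H$. By (A1) we can fix $s>0$, depending only on $\xi$ and $\eps$, so that w.h.p.\ $|\hat H-H^0|\le\eps N/2$ on $\Sigma_N-m$. With probability at least $1/20$, the field $H^0$ is bad with a witness $S=S(H^0)$, and $\hat H$ satisfies both \eqref{eq:typical} and $\log\hat Z(\Y_S)\le N(T-\eps/2)$. On this event one of the caps
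\[
 \Y^v=\{y\in\Y:R(y,v)>\eps\},\qquad v\in S\cup(-S),
\]
has $\log\hat Z(\Y^v)\ge N(T-3c)$. Given $H^0$, choose the $v$ for which this inequality is most likely. We obtain a direction $v=v(H^0)$ with
\[
 \Prob\bigl(\log\hat Z(\Y^v)\ge N(T-3c)\bigr)\ge e^{-2cN}.
\]

Now add $\lambda\sqrt N(v/\sqrt N)^{\otimes D}$ to the degree-$D$ coefficients of $H^1$. This shift has norm at most $\lambda\sqrt N$. It adds $s\beta_D\lambda NR(y,v)^D$ to $\hat H(y)$, which on $\Y^v$ is at least $\kappa\lambda N$, where $\kappa=s\beta_D\eps^D$. By (A2), applied conditionally on $H^0$, and Jensen's inequality,
\[
 \Prob\bigl(\log\hat Z(\Y)\ge N(T-3c+\kappa\lambda)\bigr)\ge e^{-(4c+\lambda^2)N}.
\]
Markov's inequality and \eqref{eq:frac} bound the same probability from above. Comparing the two bounds,
\[
 \theta\kappa\lambda-\lambda^2\le7c+K\theta^3+C\eps_1+o(1).
\]
For $\lambda=\theta\kappa/2$ the left side is $\theta^2\kappa^2/4$. The constant $\kappa$ does not depend on $\theta$, $c$ or $\eps_1$. Choosing $\theta$ with $K\theta\le\kappa^2/8$, and then $c$ and $\eps_1$ with $7c+C\eps_1<\theta^2\kappa^2/8$, gives a contradiction.

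\emph{Step 4: conclusion.} Suppose that $\hat H$ is not bad and that \eqref{eq:recenter} holds. If $|S|\le e^{cN}$, then $m+\Y_{S\cup\{e'\}}\subset\B(m,S,\eps)$, and therefore
\[
 \log Z_N(\B(m,S,\eps))\ge H_N(m)+\log\hat Z(\Y_{S\cup\{e'\}})-C\eps N\ge\FT(m)-C\eps N .
\]
The exceptional events have total probability at most $1/10+o(1)$.\qed

\section{The rate function at every level: Theorem~\ref{thm:ldp}}\label{sec:ldp}

\subsection{Three inputs and the proof of Theorem~\ref{thm:ldp}}

Call a coefficient \emph{$(q,\theta)$-admissible} if it is nondecreasing and at least $\theta$ on $[0,q)$, and nondecreasing and at most one on $[q,1)$. It may jump down at $q$. In particular $\gamma_{q,\theta}$ is $(q,\theta)$-admissible for every $\theta>0$.

\begin{proposition}[Upper bound on a shell]\label{prop:shell}
Let $q\in[0,1]$, $\theta>0$ and $s\ge0$. Let $\gamma$ be $(q,\theta)$-admissible, and let $u:[-1,1]\to\R$ be $1$-Lipschitz with $u(0)=0$. Then
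\begin{multline*}
 \lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1{N\theta}\log\E\exp\Bigl(\theta\max_{|q_m-q|\le\eta}\Bigl\{\FT(m)+s\sum_iu(m_i)\Bigr\}\Bigr)\\
 \le P(\gamma)+s\int u\,dL^\gamma_q+(1+\|\gamma\|_\infty)s^2 .
\end{multline*}
\end{proposition}

\begin{lemma}[The optimal radius minimizes its obstacle]\label{lem:radius}
Let $f>f_1$.
\begin{enumerate}
\item[(a)] The supremum in \eqref{eq:I} is infinite for $q=0$. For $q>0$ it is attained at some $\theta_q>1$.
\item[(b)] If $q$ attains the minimum in \eqref{eq:I} and $\gamma=\gamma_{q,\theta_q}$, then $q$ minimizes $\Obs_\gamma$ over $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proposition}[Lower bound on a sphere]\label{prop:sphere}
Let $q\in(0,1]$ and $\theta>0$, and suppose that $q$ minimizes $\Obs_{\gamma_{q,\theta}}$ over $[0,1]$. Then
\[
 \liminf_{N\to\infty}\frac1N\log\E\exp\Bigl(\theta\max_{q_m=q}\FT(m)\Bigr)\ge\Lambda_q(\theta).
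\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}, given these three statements]
(a) By Theorem~\ref{thm:speed} the two sequences are exponentially equivalent, so it suffices to treat $M_N$.

\emph{The function $I$.} On $[\feq,f_1]$ it is continuous and strictly increasing, from $0$ to $f_1-\xi(1)/2$, by (A7). The supremum in the last line of \eqref{eq:I} is lower semicontinuous in $(q,f)$. So the minimum is attained and $I$ is lower semicontinuous on $(f_1,\infty)$; it is finite by Lemma~\ref{lem:radius}(a). On that interval $I(f)-f$ is nondecreasing, and it is at least $-\xi(1)/2$ because $\Lambda_q(1)=\xi(1)/2$. Thus $I$ is a good rate function, strictly increasing on $[\feq,\infty)$ and left-continuous on $(\feq,\infty)$.

\emph{Upper bound.} Let $f>\feq$. For each $q\in[0,1]$ there are $\theta>0$ and a $(q,\theta)$-admissible $\gamma$ with $\theta(f-P(\gamma))\ge I(f)$. If $f\le f_1$, take $\theta_f$ and $\zeta_f$. If $f>f_1$, take $\gamma_{q,\theta}$ with $\theta=\theta_q$, or with $\theta$ large when $q=0$. Proposition~\ref{prop:shell} with $s=0$, Markov's inequality and a finite cover of $[0,1]$ give
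\begin{equation}\label{eq:upper}
 \limsup_{N\to\infty}\frac1N\log\Prob(M_N\ge Nf)\le-I(f).
\end{equation}
Since $M_N\ge N\feq$ and $I$ is increasing, this is the upper bound for closed sets. It also shows that $N^{-1}M_N\to\feq$ in probability.

\emph{Lower bound.} We use the standard tilting argument in the following form. Suppose that $\limsup_NN^{-1}\log\E e^{\theta'Y_N}\le\lambda(\theta')$ for $\theta'$ near $\theta$, that $N^{-1}\log\E e^{\theta Y_N}\to\lambda(\theta)$, and that $\lambda'(\theta)=f$. By Markov's inequality, $N^{-1}Y_N\to f$ under the measure tilted by $e^{\theta Y_N}$. Undoing the tilt gives, for every $\eps>0$,
\[
 \liminf_{N\to\infty}\frac1N\log\Prob(|N^{-1}Y_N-f|\le\eps)\ge\lambda(\theta)-\theta f .
\]

For $f\in(\feq,f_1)$ take $Y_N=\log Z_N$. Propositions~\ref{prop:guerra} and~\ref{prop:cavity} with $\beta=Q=1$, applied to $\Sigma_N$ and to $\{-1,1\}$, give $N^{-1}\log\E Z_N^\theta\to\Lambda(\theta)$ on $(0,1)$. By (A7), $\Lambda'(\theta_f)=f$.

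For $f>f_1$ let $q$ attain the minimum in \eqref{eq:I}, and take $Y_N=\max_{q_m=q}\FT(m)\le M_N$, $\lambda=\Lambda_q$ and $\theta=\theta_q$. Then $\lambda'(\theta)=f$ because $\theta_q>1$. The moment hypotheses follow from Proposition~\ref{prop:shell}, Lemma~\ref{lem:radius}(b) and Proposition~\ref{prop:sphere}.

In both cases, using Theorem~\ref{thm:speed} in the first,
\[
 \liminf_{N\to\infty}\frac1N\log\Prob\bigl(M_N\ge N(f-\eps)\bigr)\ge-I(f).
\]
By \eqref{eq:upper} and strict monotonicity, the event $\{M_N\ge N(f+\eps)\}$ is exponentially less likely. So the lower bound holds for every neighborhood of $f$. It holds at $\feq$ by convergence in probability, and at $f_1>\feq$ by left-continuity.

(b) By \cite[Theorem~2(a)]{Pei}, if $\sum_p2^p\beta_p^2<\infty$, then almost surely each maximizer $x$ of $\FT$ is interior and is a critical point of some $F_\zeta$ with $F_\zeta(x)=M_N$. Hence, up to a null set,
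$\{|N^{-1}M_N-f|\le\eps\}\subset\mathcal E_{N,\eps}(f)\subset\{M_N\ge N(f-\eps)\}$. Now use (a) and the left-continuity of $I$.

(c) When $\xi''(1)<1$ the measure $\delta_0$ minimizes $P$ \cite[Remark~6.4]{Pei}, so $f_1=\feq=\xi(1)/2$. For $q>0$ put $\lambda=\xi'(q)\le q/5$ and $\theta=1/(2\lambda)>1$. Then $\vartheta(q)\ge q\lambda/2\ge5\lambda^2/2$. With $\cosh x\le e^{x^2/2}$, formula \eqref{eq:Lq} gives
\[
 \Lambda_q(\theta)-\theta\feq\le\frac{\log2}2-\frac14-\frac58\Bigl(\frac12-\lambda\Bigr)\le\frac18-\frac3{16}=-\frac1{16}.
\]
So $I\ge1/16$ on $(\feq,\infty)$. A finite convex function on $[\feq,\infty)$ cannot jump upward at $\feq$.
\end{proof}

\subsection{The bound on a shell}

\begin{proof}[Proof of Proposition~\ref{prop:shell}]
By (A6) we may assume that $\gamma$ is a step function with $\gamma\ge\theta'$ on $[0,q)$ for some $\theta'>\theta$. Put $w_0(a)=\Phi_\gamma^*(q,a)+su(a)$, a continuous function on $[-1,1]$. Let $\Y$ be the set of $y\in(\eta\mathbb Z\cap[-1,1])^N$ with $|q_y-q|\le3\eta$. Let $L_\Y$ be the free energy \eqref{eq:L} with $\beta=1/\eta$ and $w(y)=\sum_iw_0(y_i)$.

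In the infimum defining $T$, use the measure on $[q,1]$ whose distribution function is $\gamma$ on $[q,1)$, and round $m$ to the grid. By (A3), the maximum in the statement is at most
\[
 L_\Y-\frac N2\int_q^1t\xi''\gamma\,dt+\eta\sqrt N\sup_{\cube}|\nabla H_N|+No_\eta(1).
\]
By H\"older's inequality and (A1), we may drop the gradient term at a cost $o_\eta(1)$ if we replace $\theta$ by $\theta'$. We then apply Proposition~\ref{prop:guerra} with $Q=q$. Its error $\beta\xi''(1)(3\eta)^2N$ is $No_\eta(1)$.

Since $0<\partial_x^2\Phi_\gamma(q,\cdot)\le1$, the function $\Phi_\gamma^*(q,\cdot)$ is $1$-strongly concave. Therefore
\[
 \max_a\{za+w_0(a)\}\le\Phi_\gamma(q,z)+k(z)+s^2/2,\qquad k(z)=su(\partial_x\Phi_\gamma(q,z))\in[-s,s].
\]
The terminal function $\psi_\Y$ is at most the sum of these bounds over the coordinates, plus $N\eta\log(3/\eta)$. It remains to bound $W[\gamma,\Phi_\gamma(q,\cdot)+k](0,0)$, in the notation of (A5).

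On a step $[t',t'')$ of height $\gamma'$, the Gaussian kernel weighted by $e^{\gamma'(\Phi_\gamma(t'',y)-\Phi_\gamma(t',x))}$ is the transition kernel of $X$. So the Cole--Hopf recursion carries a perturbation $k'$ of $\Phi_\gamma(t'',\cdot)$ to the perturbation $(\gamma')^{-1}\log\E[e^{\gamma'k'(X_{t''})}\mid X_{t'}=x]$ of $\Phi_\gamma(t',\cdot)$. By Jensen's inequality, this only increases when $\gamma'$ is replaced by $\bar\gamma=1+\|\gamma\|_\infty$. Iterating and using Hoeffding's lemma,
\[
 W[\gamma,\Phi_\gamma(q,\cdot)+k](0,0)-\Phi_\gamma(0,0)\le\frac1{\bar\gamma}\log\E e^{\bar\gamma k(X_q)}\le s\int u\,dL_q^\gamma+\frac{\bar\gamma s^2}2 .
\]
Adding the terms proves the proposition.
\end{proof}

\subsection{The optimal radius}

Fix $q\in(0,1]$ and $\theta>0$, and let $\alpha$ be the martingale of $\gamma=\gamma_{q,\theta}$. With $G$ and $\ell$ as in (A5), put
\[
 o(r)=\Obs_\gamma(r)-\Obs_\gamma(q),\qquad E=\E[\alpha_1G_1-\ell(\alpha_1)]+\Obs_\gamma(q).
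\]
Insert this same $\alpha$ into (A5) for the coefficient $\gamma_{r,\theta'}$. For all $r\in[0,1]$ and $\theta'>0$ we get
\begin{equation}\label{eq:tangent}
 P(\gamma_{r,\theta'})\ge E+\theta'o(0)-(\theta'-1)o(r),\qquad\text{with equality at }(r,\theta')=(q,\theta).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:radius}]
(a) For $\theta<1$, $\gamma_{q,\theta}$ is the distribution function of $\theta\delta_0+(1-\theta)\delta_q$. Hence $\Lambda\le\Lambda_q$ on $(0,1)$, with equality at $1$, and so $\Lambda_q'(1)\le f_1<f$. Thus $\theta=1$ is not a maximizer. For $q=0$ the function $\Lambda_q$ is linear and the supremum is infinite. For $q>0$, the bound $\cosh x\ge e^x/2$ gives
\[
 \Lambda_q(\theta)\ge\tfrac12\theta^2\bigl(\xi(q)+(1-q)\xi'(q)\bigr)-C\theta,
\]
so the supremum is attained.

(b) Take $\theta=\theta_q$ in \eqref{eq:tangent}. It gives
\[
 \theta'f-\Lambda_r(\theta')\le\theta'(f-E)-\theta'^2o(0)+\theta'(\theta'-1)o(r).
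\]
For $r=q$ the two sides are smooth in $\theta'$ and touch at $\theta$, where the left side has a local maximum equal to $I(f)$. Hence $f-E=2\theta o(0)$ and $I(f)=\theta^2o(0)$. In particular $o(0)>0$, because $I(f)\ge f-\xi(1)/2=f-\Lambda_0'(1)>0$. Completing the square,
\[
 \theta'f-\Lambda_r(\theta')\le I(f)-(\theta'-\theta)^2o(0)+\theta'(\theta'-1)o(r).
\]
For $r>0$ choose $\theta'=\theta_r>1$. The left side is then at least $I(f)$, by the minimality of $q$. This forces $o(r)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
By assumption $o\ge0=o(q)$. Since $\E\alpha_1^2<1$ we have $o'(1)>0$. Hence $q<1$, and $o'(q)=0$ gives $\E\alpha_q^2=q$. Let $\mu=\Law(\alpha_q)$. We bound separately the correction $T(\mu)$ and the largest energy of a point with empirical law near $\mu$.

\emph{The correction.} Let $\zeta$ be a probability measure on $[q,1]$. Apply (A5) from time $q$, conditionally on the past, with the martingale $\alpha$. The term linear in $x$ is $\alpha_qx$, and it cancels in $\Phi_\zeta^*(q,\alpha_q)$. Averaging gives
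\[
 T(\mu,\zeta)\ge\E[\alpha_1(G_1-G_q)-\ell(\alpha_1)]+\int\Obs_\gamma\,d\zeta .
\]
Since $\Obs_\gamma\ge\Obs_\gamma(q)$, it follows that
\begin{equation}\label{eq:Tlower}
 T(\mu)\ge E-\E\alpha_qG_q .
\end{equation}

\emph{A block of spins.} Fix a large integer $d$, and let $\beta=d^{1/4}>\theta$. Cut $[0,1]$ into $d$ equal intervals. On the $j$-th, choose $y_j^0$ between the infimum and the supremum of the quantile function of $\mu$, so that $(y_j^0)^2$ is the average of its square there. Then $y^0\in[-1,1]^d$, $|y^0|^2=dq$ and $W_1(\mu_{y^0},\mu)\le2/d$. Let $\Y$ be the set of rearrangements of $y^0$.

Let $(\vec\alpha,\vec G)$ consist of $d$ independent copies of $(\alpha,G)$, and let $y^*\in\Y$ be ordered like $\vec\alpha_q$. The empirical law of $\vec\alpha_q$ is at mean $W_1$-distance at most $d^{-1/2}$ from $\mu$. Hence $\E\|y^*-\vec\alpha_q\|_1\le3\sqrt d$. The martingale $y_t^*=\E[y^*\mid\mathcal F_t]$ therefore satisfies, for $t\le q$,
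\[
 \bigl|d^{-1}\E|y_t^*|^2-\E\alpha_t^2\bigr|\le6d^{-1/2},\qquad
 \bigl|d^{-1}\E\,y^*\cdot\vec G_q-\E\alpha_qG_q\bigr|\le Cd^{-1/4}.
\]

\emph{The energy.} Use the notation of Appendix~\ref{app:tilt} with $Q=q$ and $w=0$. Since $\psi_\Y(z)\ge z\cdot y$ for $y\in\Y$, the convex conjugate of $\psi_\Y$ is nonpositive on $\Y$. So (A5) with the martingale $y_t^*$ gives, for every nondecreasing $\gamma':[0,q)\to[\theta,\beta]$,
\[
 \frac1d\mathcal P_\Y(\gamma')\ge\E\alpha_qG_q+\frac12\int_0^q\xi''\gamma'(t)(\E\alpha_t^2-t)\,dt-Cd^{-1/4}.
\]
After an integration by parts, the middle term equals $\gamma'(0+)o(0)+\int_{(0,q)}o\,d\gamma'$, which is at least $\theta o(0)$.

Now apply Proposition~\ref{prop:cavity}. The set $\Y_N$ has at most $d^N$ points. Each has self-overlap $q$ and empirical law within $2/d+o(1)$ of $\mu$. Hence
\[
 \liminf_{N\to\infty}\frac1{N\theta}\log\E\exp\Bigl(\theta\max_{\Y_N}H_N\Bigr)\ge\E\alpha_qG_q+\theta o(0)-(C+\log d)d^{-1/4}.
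\]
Add \eqref{eq:Tlower}, use the continuity of $T$, and let $d\to\infty$. The resulting lower bound is $E+\theta o(0)$, which equals $P(\gamma_{q,\theta})=\Lambda_q(\theta)/\theta$ by \eqref{eq:tangent}.
\end{proof}

\section{Localization and the field law: Theorem~\ref{thm:loc}}\label{sec:loc}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Fix $\mu\notin\mathcal L_f$, with second moment $q$. We first find $\theta>0$ and a $(q,\theta)$-admissible $\gamma$ such that
\begin{equation}\label{eq:alt}
 \theta(f-P(\gamma))>I(f),\qquad\text{or}\qquad\theta(f-P(\gamma))=I(f)\ \text{ and }\ L_q^\gamma\ne\mu .
\end{equation}
If $q=0$, take a measure that minimizes $P$, and $\theta$ large. If $q>0$ and $f>f_1$, take $\theta_q$ and $\gamma_{q,\theta_q}$. The second alternative holds when $q$ attains the minimum in \eqref{eq:I}, and the first holds otherwise.

Let $q>0$ and $f\le f_1$, and take $\theta=\theta_f$. If $q$ minimizes $\Obs_{\zeta_f}$ over $(0,1]$, then $\gamma=\zeta_f$ satisfies the second alternative. Otherwise pick $r\in(0,1]$ with $\Obs_{\zeta_f}(r)<\Obs_{\zeta_f}(q)$. Put $\gamma=\zeta_f+\eps\ind_{[r,q)}$ if $r<q$, and $\gamma=\zeta_f-\eps\ind_{[q,r)}$ if $r>q$. This is admissible for $\eps\le\theta_f$, and by (A6)
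\[
 P(\gamma)\le P(\zeta_f)+\eps\bigl(\Obs_{\zeta_f}(r)-\Obs_{\zeta_f}(q)\bigr)+K\eps^2 .
\]
So the first alternative holds for small $\eps$.

Under the first alternative put $s=0$. Under the second, choose a $1$-Lipschitz $u$ with $u(0)=0$ and $\int u\,d(\mu-L_q^\gamma)>0$, and take $s>0$ small. In both cases
\[
 \theta\Bigl(f-P(\gamma)+s\int u\,d(\mu-L_q^\gamma)-(1+\|\gamma\|_\infty)s^2\Bigr)>I(f).
\]
Proposition~\ref{prop:shell} and Markov's inequality give a neighborhood $\mathcal U$ of $\mu$ and $\delta,c>0$ such that, for all large $N$,
\[
 \Prob\bigl(\exists m:\ \mu_m\in\mathcal U,\ \FT(m)\ge N(f-\delta)\bigr)\le e^{-N(I(f)+c)}.
\]
Finitely many such neighborhoods cover the compact set $\{\mu:W_1(\mu,\mathcal L_f)\ge\kappa\}$.
\end{proof}

\section{Open problems}

\begin{itemize}
\item \emph{The constant at speed $N^2$.} We do not prove that $N^{-2}\log\Prob(\log Z_N<N(\feq-t))$ converges. For the SK model at low temperature, \cite{PR} predicts a limit of order $t^{12/5}$ as $t\downarrow0$. When $\beta_2=0$, we do not determine whether the lower tail has a speed larger than $N^2$.
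\item \emph{External fields.} Theorem~\ref{thm:speed}(b) allows a field, but Theorems~\ref{thm:ldp} and~\ref{thm:loc} do not.
\item \emph{Hessians.} We have not extended the spectral and stability results of \cite{Pei} to non-convex mixtures or to levels $f\ge f_1$.
\end{itemize}

\appendix

\section{Gaussian bounds and the Parisi equation}\label{app:facts}

The following facts are known. None of them assumes convexity of $\xi$ on $[-1,1]$.

\paragraph{(A1) Gradients.} The series \eqref{eq:H} converges almost surely in $C^1(\cube)$. The variable $\sup_{\cube}|\nabla H_N|$ has mean at most $C\sqrt N$ and is a $C$-Lipschitz function of $g$. So it is at most $C\sqrt N$ w.h.p., and
$\E\exp(s\sqrt N\sup|\nabla H_N|)\le e^{CN(s+s^2)}$ for $s\ge0$. This follows from the bound $C\sqrt{Np\log p}$ on the mean injective norm of $g^{(p)}$ and from Gaussian concentration. For polynomial $\xi$ the same holds on the ball of radius $3\sqrt N$, uniformly over bounded degrees and coefficients.

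\paragraph{(A2) Shifts.} For a square-summable $h$ and a Borel set $U$,
\[
 \Prob(g\in U)\ge e^{-|h|^2}\Prob(g+h\in U)^2 .
\]
This is the Cauchy--Schwarz inequality applied to the Cameron--Martin density.

\paragraph{(A3) The TAP correction.} For a probability measure $\zeta$ one has $0\le\Phi_\zeta(t,x)-\log\cosh x\le\xi'(1)/2$ and $0<\partial_x^2\Phi_\zeta\le1$, and $\Phi_\zeta$ is $\xi''(1)$-Lipschitz in $t$. The functional $T$ is $W_1$-continuous. For every $\eps>0$, removing all degrees above a large enough $D$ changes $T$ by at most $\eps$, and w.h.p.\ changes $H_N$ by at most $\eps N$ on the cube. See \cite[Theorem~12]{CPS} and \cite[Appendix~A and Lemmas~C.2--C.3]{Pei}.

\paragraph{(A4) The band theorem.} Let $B_n(m,\eps')$ be the set of $(\sigma^1,\dots,\sigma^n)\in\Sigma_N^n$ with $|R(\sigma^i,m)-q_m|<\eps'$ and $|R(\sigma^i,\sigma^j)-q_m|<\eps'$ for all $i\ne j$. Put
\[
 F_n(m)=\frac1n\log\Bigl(2^{-nN}\sum_{B_n(m,\eps')}e^{H_N(\sigma^1)+\dots+H_N(\sigma^n)}\Bigr).
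\]
Let $\xi$ be a polynomial and fix an accuracy $t>0$. If $\eps'$ is small enough and then $n$ is large enough, w.h.p.\ $|F_n(m)-\FT(m)|<tN$ for all $m\in\cube$ \cite[Theorem~1]{CPS}.

\paragraph{(A5) The martingale formula.} For a Lipschitz $\psi:\R^d\to\R$ and a coefficient $\gamma$ on $[0,Q)$, let $W=W[\gamma,\psi]$ solve
$\partial_tW+\frac12\xi''(\Delta W+\gamma|\nabla W|^2)=0$ with $W(Q,\cdot)=\psi$. It is given by the Cole--Hopf recursion for step functions and by $L^1$-continuity in general, and it is monotone in $\psi$.

Let $\psi$ be smooth and convex with bounded derivatives, and put $\ell_\psi(a)=\sup_x\{a\cdot x-\psi(x)\}$ and $\ell=\ell_{\log\cosh}$. Let $G_t=\int_0^t\sqrt{\xi''}\,dB$, with $B$ a Brownian motion in $\R^d$ and $(\mathcal F_t)$ its filtration. Every bounded martingale $\alpha$ satisfies
\[
 W(s,x)\ge\E\bigl[\alpha_Q\cdot(x+G_Q-G_s)-\ell_\psi(\alpha_Q)\bigr]+\frac12\int_s^Q\xi''\gamma\,\E|\alpha_t|^2\,dt .
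\]
Equality holds for $\alpha_t=\nabla W(t,X_t)$, with $X$ the Auffinger--Chen process started at $(s,x)$. Indeed, It\^o's formula gives the control inequality of \cite{AC15b},
\[
 W(s,x)\ge\E\,\psi\Bigl(x+\int_s^Q\xi''\gamma\,\alpha_t\,dt+G_Q-G_s\Bigr)-\frac12\int_s^Q\xi''\gamma\,\E|\alpha_t|^2\,dt .
\]
One then uses $\psi(y)\ge\alpha_Q\cdot y-\ell_\psi(\alpha_Q)$ and $\E\,\alpha_Q\cdot\alpha_t=\E|\alpha_t|^2$. Both inequalities are equalities for the stated martingale.

\paragraph{(A6) Variation of the coefficient.} Let $\alpha,\alpha'$ be the martingales of two coefficients $\gamma,\gamma'$, started at $(s,x)$ and driven by the same Brownian motion. Then $t\mapsto\E\alpha_t^2$ is continuous, $\E|\alpha_t-\alpha'_t|\le K\|\gamma-\gamma'\|_{L^1}$, and
\[
 0\le\Phi_{\gamma'}(s,x)-\Phi_\gamma(s,x)-\frac12\int_s^1\xi''(\gamma'-\gamma)\,\E\alpha_t^2\,dt\le K\|\gamma-\gamma'\|_{L^1}^2 .
\]
Here $K$ depends only on $\xi$ and on a bound for the coefficients \cite[Lemmas~A.3, A.5 and~A.7]{Pei}.

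\paragraph{(A7) The function $\Lambda$.} It is convex and continuous on $[0,1]$ and differentiable on $(0,1)$, with $\Lambda'_+(0)=\feq$ and $\Lambda(1)=\xi(1)/2$. Every $f\in(\feq,f_1)$ equals $\Lambda'(\theta_f)$ with $\theta_f\in(0,1)$. The function $f\mapsto\max_{0\le\theta\le1}\{\theta f-\Lambda(\theta)\}$ is continuous and strictly increasing on $[\feq,\infty)$ and vanishes at $\feq$ \cite[Lemmas~A.9--A.10 and Proposition~A.11]{Pei}.

\section{Interpolation and the cavity method under a tilt}\label{app:tilt}

Fix $0<\theta<\beta$ and $Q\ge0$. For a finite nonempty $\Y\subset\R^d$, a function $w:\Y\to\R$ and a coefficient $\gamma$ on $[0,Q)$, put
\[
 \psi_\Y(z)=\frac1\beta\log\sum_{y\in\Y}e^{\beta(z\cdot y+w(y))},\qquad
 \mathcal P_\Y(\gamma)=W[\gamma,\psi_\Y](0,0)-\frac d2\int_0^Qt\xi''\gamma\,dt .
\]
When $d=N$, put also
\begin{equation}\label{eq:L}
 L_\Y=\frac1\beta\log\sum_{y\in\Y}e^{\beta(H_N(y)+w(y))}.
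\end{equation}
Let $\mathcal N$ be the set of nondecreasing functions $\gamma:[0,Q)\to[\theta,\beta]$.

\begin{proposition}[Interpolation bound]\label{prop:guerra}
Let $\bar q\ge Q$ be smaller than the radius of convergence of $\xi$. Suppose that every $y\in\Y\subset\R^N$ has $q_y\le\bar q$ and $|q_y-Q|\le\eps$. Then, for every $\gamma\in\mathcal N$,
\[
 \frac1\theta\log\E e^{\theta L_\Y}\le\mathcal P_\Y(\gamma)+\beta\xi''(\bar q)\eps^2N+o(N).
\]
The term $o(N)$ depends only on $\theta$, $\beta$ and an upper bound for $\xi(\bar q)$.
\end{proposition}

\begin{proposition}[Cavity bound]\label{prop:cavity}
Let $w=0$, and let $\Y\subset[-1,1]^d$ have $|y|^2=dQ>0$ for all $y\in\Y$. For $N=kd+j$ with $0\le j<d$ put $\Y_N=\Y^k\times\{\sqrt Q\}^j$. Then
\[
 \liminf_{N\to\infty}\frac1{N\theta}\log\E e^{\theta L_{\Y_N}}\ge\frac1d\inf_{\gamma\in\mathcal N}\mathcal P_\Y(\gamma).
\]
\end{proposition}

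Replacing $(\xi,w,\theta,\gamma)$ by $(\beta^2\xi,\beta w,\theta/\beta,\gamma/\beta)$ reduces both statements to $\beta=1$ and $\theta\in(0,1)$. We assume this from now on.

\subsection{Tilted systems and the Ghirlanda--Guerra identities}

A \emph{system} is a countable family of positive random weights $w_a$ with $\E(\sum_aw_a)^\theta<\infty$, together with deterministic unit vectors $e_a\in\R^N$ that take finitely many values. Let $h_p$, $p\ge1$, be further independent centered Gaussian fields with covariances $(e\cdot e')^p$. For $x\in[1,2]^{\mathbb N}$ put
\[
 w_a(x)=w_a\exp\Bigl(N^{1/4}\sum_p2^{-p}x_ph_p(e_a)\Bigr),\qquad Z(x)=\sum_aw_a(x),\qquad\varphi(x)=\frac1\theta\log\E Z(x)^\theta .
\]
Let $\nu$ be the expectation under which the randomness is tilted by $Z(x)^\theta$ and replicas $a^1,a^2,\dots$ are then drawn with probabilities $w_a(x)/Z(x)$. We write $\E_x$ for the average over independent uniform $x_p$.

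Suppose that the weights contain the exponential of an independent centered Gaussian field whose bounded covariance $C_t$ is affine in $t$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
 \partial_t\varphi=\tfrac12\nu\bigl(\dot C(a^1,a^1)-(1-\theta)\dot C(a^1,a^2)\bigr).
\end{equation}
In particular, changing a covariance uniformly by $\delta$ changes $\varphi$ by at most $\delta$. So the perturbation changes $\varphi$ by $O(\sqrt N)$.

Let $(u_k)$ be a Poisson process with intensity $\theta u^{-1-\theta}du$ on $(0,\infty)$, and attach to each point an independent copy of the perturbed system. Let $\langle\cdot\rangle$ be the average over replicas $(k^l,a^l)$ drawn with weights $u_kw_a^k(x)$. Their overlaps are $\rho_{ll'}=\ind\{k^l=k^{l'}\}\,e_{a^l}\cdot e_{a^{l'}}$. By the invariance property of this process \cite[Theorem~2.6]{Pan}, the points $u_kZ^k(x)$ have the law of $e^{\varphi(x)}u_k$, and they carry independent copies tilted by $Z(x)^\theta$. This has three consequences.
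\begin{itemize}
\item One replica, together with its copy, has the same law under $\E\langle\cdot\rangle$ as under $\nu$.
\item $\E\langle\ind\{k^1=k^2\}F(a^1,a^2)\rangle=(1-\theta)\nu(F)$. In particular $\rho_{12}=0$ with probability at least $\theta$.
\item Multiplying the weights by independent factors $e^{Y(a)}$ changes $\varphi$ by $\E\log\langle e^Y\rangle$, where $Y$ is drawn independently in each copy.
\end{itemize}

\begin{lemma}[Ghirlanda--Guerra identities]\label{lem:gg}
Take any sequence of systems with $N\to\infty$, and sets $\mathcal X_N\subset[1,2]^{\mathbb N}$ of measure bounded away from zero. There are $x_N\in\mathcal X_N$ such that every subsequential limit in law of $(\rho_{ll'})$ under $\E\langle\cdot\rangle$ satisfies the Ghirlanda--Guerra identities.
\end{lemma}

\begin{proof}
Differentiation gives
\begin{align*}
 \partial_{x_p}\varphi&=N^{1/2}4^{-p}x_p\bigl(1-\E\langle\rho_{12}^p\rangle\bigr)\in[0,\,2N^{1/2}4^{-p}],\\
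 \partial_{x_p}^2\varphi&=N^{1/2}4^{-p}\bigl(\nu(h_p^2)-(1-\theta)\nu(h_p(e_{a^1})h_p(e_{a^2}))-\theta\nu(h_p)^2\bigr)\ge\theta N^{1/2}4^{-p}\Var_\nu(h_p).
\end{align*}
Integrating in $x_p$ gives $\E_x\Var_\nu(h_p)\le2/\theta$. Let $F$ be a monomial in the overlaps of $n$ replicas. Apply Gaussian integration by parts to the covariance, under $\E\langle\cdot\rangle$, of $F$ with the value of $h_p$ at the first replica. This yields
\[
 \Bigl|n\E\langle F\rho_{1,n+1}^p\rangle-\E\langle F\rangle\E\langle\rho_{12}^p\rangle-\sum_{l=2}^n\E\langle F\rho_{1l}^p\rangle\Bigr|\le2^pN^{-1/4}\Var_\nu(h_p)^{1/2}.
\]
The sum $\sum_p2^{-p}\Var_\nu(h_p)$ has $\E_x$-mean at most $2/\theta$. By Markov's inequality it stays bounded along some choice of $x_N\in\mathcal X_N$. The left sides above then tend to zero, which is the claim.
\end{proof}

We use the following theorem \cite[Chapter~2 and Section~3.6]{Pan}. Let $(\rho_{ll'})$ be a weakly exchangeable positive semidefinite array with unit diagonal that satisfies the Ghirlanda--Guerra identities. Then $\rho_{12}\ge0$ almost surely (Talagrand's positivity principle). Moreover, by Panchenko's ultrametricity theorem, the array is the limit in law of the overlap arrays of any sequence of finite Ruelle cascades whose overlap laws converge to $\Law(\rho_{12})$.

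Together with Lemma~\ref{lem:gg}, positivity shows that
\begin{equation}\label{eq:pos}
 r_N:=\sup_{\text{systems in }\R^N}\E_x\E\langle(\rho_{12})_-\rangle\longrightarrow0 .
\end{equation}
Indeed, if $r_N>2a>0$ along a subsequence, choose systems that nearly attain the supremum. The sets $\mathcal X_N=\{x:\E\langle(\rho_{12})_-\rangle\ge a\}$ then have measure at least $a$, and the lemma gives a contradiction.

\subsection{Proofs of the two bounds}

\begin{proof}[Proof of Proposition~\ref{prop:guerra}]
The error term will not depend on $\gamma$. By $L^1$-continuity we may therefore assume that $\gamma=\gamma_l$ on $[q_l,q_{l+1})$, where $0=q_0<\dots<q_r=Q$ and $\theta=\gamma_0<\dots<\gamma_{r-1}<1$. Let $(v_\tau)_{\tau\in\mathbb N^{r-1}}$ be the unnormalized weights of a Ruelle cascade with parameters $\gamma_1,\dots,\gamma_{r-1}$. For $r=1$, or $Q=0$, take a single unit weight. Since $\theta<\gamma_1$, the number $\varphi_*=\theta^{-1}\log\E(\sum_\tau v_\tau)^\theta$ is finite.

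For leaves whose last common ancestor has depth $l$, put $q_{\tau\tau'}=q_{l+1}$; thus $q_{\tau\tau}=Q$. Let $z_1,\dots,z_N$ and $Y$ be independent centered Gaussian fields on the leaves, with covariances $\xi'(q_{\tau\tau'})$ and $N\vartheta(q_{\tau\tau'})$. For $t\in[0,1]$ consider the system with weights
\[
 w_{(y,\tau)}=v_\tau\exp\bigl(w(y)+\sqrt t\,(H_N(y)+Y(\tau))+\sqrt{1-t}\,z(\tau)\cdot y\bigr)
\]
and vectors $e_{(y,\tau)}=y/|y|$ (any unit vector if $y=0$). Applying the invariance property level by level, as in \cite[Theorem~2.9]{Pan}, evaluates the endpoints. Up to the error $O(\sqrt N)$ from the perturbation,
\[
 \varphi|_{t=0}=\varphi_*+W[\gamma,\psi_\Y](0,0),\qquad
 \varphi|_{t=1}=\varphi_*+\frac1\theta\log\E e^{\theta L_\Y}+\frac N2\int_0^Qs\xi''\gamma\,ds .
\]
Put $\mathcal D(R,q)=\xi(R)-R\xi'(q)+\vartheta(q)$. By \eqref{eq:ibp},
\[
 \partial_t\varphi=\frac N2\nu\Bigl(\mathcal D(q_{y^1},Q)-(1-\theta)\mathcal D\bigl(R(y^1,y^2),q_{\tau^1\tau^2}\bigr)\Bigr).
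\]
The first term inside $\nu$ is at most $\xi''(\bar q)\eps^2$. For $R\ge0$ we have $\mathcal D(R,q)\ge0$, by the convexity of $\xi$ on $[0,\bar q]$. For $R=R(y^1,y^2)<0$ we have
$\mathcal D(R,q)\ge-\xi(|R|)\ge-\xi(\bar q)\,|e_{a^1}\cdot e_{a^2}|$. Hence $\E_x\partial_t\varphi\le N(\xi''(\bar q)\eps^2+\xi(\bar q)r_N)$. Integrate in $t$ and use \eqref{eq:pos}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cavity}]
Let $\varphi_N(x)$ belong to the system with weights $e^{H_N(y)}$ and vectors $y/|y|$, $y\in\Y_N$. It suffices to prove that
\[
 \liminf_{N\to\infty}\E_x\bigl(\varphi_{N+d}(x)-\varphi_N(x)\bigr)\ge\inf_{\gamma\in\mathcal N}\mathcal P_\Y(\gamma).
\]
We have $\Y_{N+d}=\Y\times\Y_N$. Put $K_N(R)=(N+d)\xi(NR/(N+d))$. Uniformly in $|R|\le1$ and $\epsilon,\epsilon'\in\Y$,
\begin{align*}
 (N+d)\,\xi\Bigl(\frac{NR+\epsilon\cdot\epsilon'}{N+d}\Bigr)&=K_N(R)+(\epsilon\cdot\epsilon')\xi'(R)+O(1/N),\\
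 N\xi(R)&=K_N(R)+d\,\vartheta(R)+O(1/N).
\end{align*}
The covariances of the perturbations at sizes $N$ and $N+d$ differ by $O(N^{-1/2})$. Let $\langle\cdot\rangle$ refer to the system on $\Y_N$ whose Hamiltonian has covariance $K_N$. By \eqref{eq:ibp}, uniformly in $x$,
\[
 \varphi_{N+d}(x)-\varphi_N(x)=\mathcal C_N(x)+o(1),\qquad\mathcal C_N(x)=\E\log\langle e^{\psi_\Y(z)}\rangle-\E\log\langle e^Y\rangle .
\]
Here $z_1,\dots,z_d$ and $Y$ are independent centered Gaussian fields with covariances $\xi'(Q\rho_{12})$ and $d\,\vartheta(Q\rho_{12})$.

By Jensen's inequality $\mathcal C_N$ is uniformly bounded. So for $\delta>0$ the sets $\mathcal X_N=\{x:\mathcal C_N(x)\le\E_x\mathcal C_N+\delta\}$ have measure bounded away from zero. Take $x_N$ from Lemma~\ref{lem:gg}. Pass to a subsequence that realizes $\liminf_N\E_x\mathcal C_N$ and along which the overlap array converges in law. The limit law $\zeta$ of $Q\rho_{12}$ lives on $[0,Q]$, and $\zeta(\{0\})\ge\theta$ because $\{0\}$ is closed.

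The quantity $\mathcal C_N$ is a continuous functional of the law of the overlap array, as in \cite[Theorem~1.3]{Pan}. To see this, truncate $\psi_\Y(z)$ and $Y$; their Gaussian tails make the error uniformly small. Then approximate the logarithm by a polynomial. Each resulting moment is the expectation of a continuous function of finitely many overlaps.

Choose finitely supported $\zeta_n\to\zeta$ with $\zeta_n(\{0\})\ge\theta$ and an atom at $Q$. For the Ruelle cascade with overlap law $\zeta_n$, the functional equals $\mathcal P_\Y(\zeta_n)$ \cite[Theorem~2.9]{Pan}. By the theorem quoted after Lemma~\ref{lem:gg}, these cascades have the same limiting overlap array as our systems. Hence
\[
 \liminf_{N\to\infty}\E_x\mathcal C_N+\delta\ge\lim_N\mathcal C_N(x_N)=\lim_n\mathcal P_\Y(\zeta_n)\ge\inf_{\gamma\in\mathcal N}\mathcal P_\Y(\gamma).
\]
Let $\delta\downarrow0$.
\end{proof}

\end{document}
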